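\documentclass{amsart}

\usepackage{amsfonts, amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\e}{\varepsilon}
\renewcommand{\ll}{\langle\hspace{-.7mm}\langle}
\newcommand{\rr}{\rangle\hspace{-.7mm}\rangle}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Large groups and relations of bounded exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $H$ be a normal subgroup of finite index in a group $G$, suppose
that $H$ maps onto a non--abelian free group, and let
$g_1,\ldots ,g_k\in H$. Lackenby and Olshanskii--Osin proved that
adding the relations $g_1^n=\cdots =g_k^n=1$ to $G$ yields a large
group once $n$ exceeds a bound depending on these data. We show that
every composite $n\ge 665^2$ works, whatever $G$, $H$, $k$ and the
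elements $g_i$ are. We deduce this from an approximation theorem,
proved in the second part of the paper: for every normal subgroup $R$
of a finitely generated free group $F$ and every $m\ge 2$, the group
$F/R^m[R,R]$ is a limit of subgroups of cubulated hyperbolic groups.
In particular, there are infinite finitely generated groups of finite
exponent that are limits of finite groups.
\end{abstract}

\maketitle


\section{Introduction}


A group is called {\it large} if it has a subgroup of finite index
with a non--abelian free quotient. We write $\ll S\rr ^G$ for the
smallest normal subgroup of $G$ containing $S$, and $G^n$ for the
subgroup generated by all $n$th powers in $G$. If $F$ is free of rank
$r$, then $B(r,n)=F/F^n$ is the free Burnside group.

Let $H$ be a normal subgroup of finite index in $G$ that maps onto a
non--abelian free group, and let $g_1,\ldots ,g_k\in H$. Lackenby
\cite{Lac} (for finitely generated $G$) and Olshanskii and Osin
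\cite[Theorem 1.1]{OO} proved that $G/\ll g_1^n,\ldots ,g_k^n\rr ^G$ is
large for all sufficiently big $n$. Their bounds depend on the
elements $g_i$. A theorem of Button and Thillaisundaram \cite{BT}
gives the same conclusion whenever $n$ is divisible by a prime power
exceeding $k|G:H|$ (see Remark \ref{primes}). This condition does not
involve the elements, but it still involves their number. We prove
that for composite exponents an absolute bound suffices.

\begin{thm}\label{main}
Suppose that $n$ has a proper divisor $d$ such that $B(2,d)$ is
infinite. This holds for every composite $n\ge 665^2$ and for every
even $n\ge 16000$. Then for every group $G$, every normal subgroup
$H$ of finite index in $G$ that maps onto a non--abelian free group,
and every finite collection $g_1,\ldots ,g_k\in H$, the group
$G/\ll g_1^n,\ldots ,g_k^n\rr ^G$ is large.
\end{thm}

Some assumption of this kind is necessary. If $B(2,n)$ is finite, it
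is defined by finitely many $n$th powers, and the conclusion fails for
the free group of rank $2$. Among big exponents, Theorem \ref{main}
omits exactly the primes. We do not settle that case; see Problem
\ref{prob}.

The proofs in \cite{Lac, OO, BT} rest on counting generators and
relations in subgroups of finite index. Such a count is of no help
when $n$ is fixed and $k$ is arbitrary. We use the following result
instead, in which nothing is assumed about the group $F/R$.

\begin{thm}\label{approx}
Let $F$ be a free group with a finite basis $\mathcal A$, let
$R\lhd F$, and let $m\ge 2$, $\ell \ge 1$ be integers. Then there are
a hyperbolic group $\Gamma $, acting properly and cocompactly on a
CAT(0) cube complex, and a homomorphism $\rho \colon F\to \Gamma $ such
that $\ker \rho \le R^m[R,R]$ and $\ker \rho $ contains every element
of $R^m[R,R]$ of length at most $\ell $.
\end{thm}

\begin{cor}\label{cor1}
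\begin{enumerate}
\item[(a)] Let $\langle \mathcal A\mid w_1,\ldots ,w_k\rangle $ be a
finite presentation of an infinite group, with $|\mathcal A|\ge 2$.
Then $\langle \mathcal A\mid w_1^m,\ldots ,w_k^m\rangle $ is large for
every $m\ge 2$.

\item[(b)] If $n$ is as in Theorem \ref{main}, then every finitely
presented group that maps onto $B(2,n)$ is large.
\end{enumerate}
\end{cor}

A finitely generated group $F/N$ is {\it LEF} (locally embeddable into
finite groups \cite{VG}) if for every $\ell $ some normal subgroup of
finite index in $F$ has the same elements of length at most $\ell $ as
$N$.

\begin{cor}\label{cor2}
\begin{enumerate}
\item[(a)] For every normal subgroup $R$ of a finitely generated free
group $F$ and every $m\ge 2$, the groups $F/R^m[R,R]$ and $F/[R,R]$ are
LEF.

\item[(b)] If $n$ is as in Theorem \ref{main}, then there is an
infinite $2$--generated LEF group of exponent dividing $n$. In
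particular, for every $\ell $ there are arbitrarily big finite groups
$\langle a,b\rangle $ in which $w^n=1$ for all words $w(a,b)$ of length
at most $\ell $.
\end{enumerate}
\end{cor}

Part (b) contrasts with Zelmanov's theorem \cite{Z}, which bounds the
order of a finite group $\langle a,b\rangle $ if $w^n=1$ holds for {\it
all} words. We know of no earlier example of an infinite finitely
generated LEF group of finite exponent. By part (a), every finitely
generated group is the quotient of an LEF group by a normal subgroup
of exponent at most $2$. Since non--sofic groups exist (see \cite{FF}
and the work of OpenAI cited there), soficity does not pass to
quotients by abelian normal subgroups.

The closest predecessor of Theorem \ref{approx} is due to Osajda
\cite{Osa}. Using walls in homology covers, an idea of Wise, he made
$F/R^m[R,R]$ act with unbounded orbits on a CAT(0) cube complex when
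$F/R$ is infinite. He deduced that $B(r,md)$ does not have property (T)
if $B(r,d)$ is infinite. We take from him the passage from exponent
$d$ to exponent $md$ through this group. His action does not by itself
provide finite quotients. To obtain them, we construct approximating
groups to which Agol's theorem \cite{Ag} applies.

Three further ideas are borrowed. Complexes of finite groups with
retractions were used by Januszkiewicz and \'Swi\k{a}tkowski \cite{JS}
to produce hyperbolic groups. The method of excluding short cycles of
cosets by letting a group act on amalgams of smaller groups comes from
Otto \cite{Ott} and Auinger, Bitterlich and Otto \cite{ABO}. Our cube
complex $D$ is modelled on the one used by Charney and Davis \cite{CD}
for Artin groups of type FC. We prove the facts that we need about
these constructions.


\section{Proof of Theorem \ref{main}}


In this section we assume Theorem \ref{approx}; it is proved
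independently in Section \ref{sec3}. We need two published results.

\begin{thm}[Agol \cite{Ag}, Haglund--Wise \cite{HW},
Antol\'{\i}n--Minasyan \cite{AM}]\label{Agol}
Let $\Gamma $ be a hyperbolic group acting properly and cocompactly on
a CAT(0) cube complex. Then $\Gamma $ is residually finite, and every
subgroup of $\Gamma $ is either virtually abelian or large.
\end{thm}

Indeed, by \cite[Theorem 1.1]{Ag} and \cite{HW}, a subgroup of finite
index in $\Gamma $ embeds in a finitely generated right-angled Artin
group. Such a group is residually finite, and by \cite{AM} each of its
non--abelian subgroups maps onto the free group of rank $2$.

\begin{thm}[Adian \cite{Ad}, Lysenok \cite{Lys}]\label{Burn}
The group $B(2,d)$ is infinite for every odd $d\ge 665$ and for every
$d\ge 8000$.
\end{thm}

\begin{lem}\label{large}
Let $F$ be a non--abelian free group of finite rank, $R$ a normal
subgroup of infinite index, and $m\ge 2$. Then $F/\ll S\rr ^F$ is large
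for every finite subset $S$ of $R^m[R,R]$.
\end{lem}

\begin{proof}
Apply Theorem \ref{approx} with $\ell $ at least the length of every
element of $S$. We obtain epimorphisms
$$
F/\ll S\rr ^F\twoheadrightarrow \rho (F)\twoheadrightarrow F/R^m[R,R].
$$
By Theorem \ref{Agol}, it is enough to check that $F/R^m[R,R]$ is not
virtually abelian. This is clear if $R=\{ 1\} $. Otherwise $R$ is free
of infinite rank, being a non--trivial normal subgroup of infinite
index. Then $R/R^m[R,R]$ is not finitely generated, whereas all
subgroups of a finitely generated virtually abelian group are finitely
generated.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $n$ is even and $n\ge 16000$, we may take $d=n/2$ by Theorem
\ref{Burn}. If $n\ge 665^2$ is odd and composite, its greatest proper
divisor $d$ is odd and $d\ge \sqrt n\ge 665$. This justifies the
numerical assertion.

We reduce to a free group as in \cite{Lac, OO}. Choose an epimorphism
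$\e \colon H\to F$, where $F$ is free of rank $2$. Let $Z$ consist of
the elements $t^{-1}g_it$, where $1\le i\le k$ and $t$ runs over a
transversal of $H$ in $G$. Then $Z\subseteq H$, $|Z|\le k|G:H|$, and
$$
\ll g_1^n,\ldots ,g_k^n\rr ^G=\ll z^n\mid z\in Z\rr ^H.
$$
Thus the image of $H$ in $G/\ll g_1^n,\ldots ,g_k^n\rr ^G$, which has
finite index, maps onto $F/\ll S\rr ^F$, where
$S=\{ \e (z)^n\mid z\in Z\} $. Put $R=F^d$ and $m=n/d\ge 2$. The index
of $R$ is infinite, and $\e (z)^n=(\e (z)^d)^m\in R^m$. Hence
$F/\ll S\rr ^F$ is large by Lemma \ref{large}, and the theorem follows.
\end{proof}

\begin{rem}\label{primes}
By \cite[Theorem 2.2]{BT}, the group
$\langle a,b\mid w_1^n,\ldots ,w_s^n\rangle $ is large if $n$ is
divisible by a prime power greater than $s$. In the proof above
$s\le k|G:H|$. So the only exponents $n\ge 665^2$ for which
$G/\ll g_1^n,\ldots ,g_k^n\rr ^G$ could fail to be large are the primes
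not exceeding $k|G:H|$. Any improvement of Theorem \ref{Burn}, such as
\cite{ART}, lowers the constant $665^2$.
\end{rem}

\begin{proof}[Proof of Corollary \ref{cor1}]
For (a), apply Lemma \ref{large} to $R=\ll w_1,\ldots ,w_k\rr ^F$. For
(b), let $F$ have rank $2$ and let a finitely presented group $L$ map
onto $F/F^n$. Lift the images of the generators of $L$ to $F$. Finitely
many elements of $F^n$ suffice to ensure that, modulo them, these lifts
satisfy the relations of $L$ and generate $F$. So $L$ maps onto
$F/\ll S\rr ^F$ for a finite set $S\subseteq F^n\le (F^d)^{n/d}$, and
Lemma \ref{large} applies with $R=F^d$.
\end{proof}


\section{Constructing hyperbolic approximations}\label{sec3}


Fix $F$, $\mathcal A$, $R$, $m$, $\ell $ as in Theorem \ref{approx}. Let
$Q=F/R$ and denote the image of $w\in F$ in $Q$ by $\bar w$. The Cayley
graph of $Q$ has the edge set $E=Q\times \mathcal A$, where $e=(g,a)$
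leads from $e_-=g$ to $e_+=g\bar a$. Loops and multiple edges are
allowed. We say that two vertices are {\it far apart} if their distance
exceeds $\ell $. A possibly empty subset of $Q$ of diameter at most
$2\ell $ is called a {\it clique}. The cardinalities of cliques are
bounded by some number $\nu $. We abbreviate $T\sm \{ x\} $ to $T\sm x$
and $T\cup \{ x\} $ to $T\cup x$.

The plan is as follows. We construct a group $P$ generated by $E$ and a
hyperbolic CAT(0) cube complex $D$ with an action of $P\rtimes Q$. This
action has vertex stabilizers isomorphic to $Q$. We then find a convex
subcomplex that avoids these vertices and is invariant under the image
of $F$.

Let $\Phi $ be the free group with basis $E$. For $T\subseteq Q$, let
$\Phi _T$ be generated by the edges with both ends in $T$, and let
$r_T\colon \Phi \to \Phi _T$ be the retraction that kills all other
edges. Then $r_Tr_U=r_{T\cap U}$.

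Let $\mathcal T$ be a collection of subsets of $Q$ that is closed under
taking subsets. We call a family of normal subgroups
$N_T\lhd \Phi _T$, $T\in \mathcal T$, {\it compatible} if
$$
N_U\le N_T\quad \text{and}\quad r_U(N_T)\le N_U\qquad
\text{whenever } U\subseteq T\in \mathcal T.
$$
Given such a family, we put $P_T=\Phi _T/N_T$. For $U\subseteq T$ we
have $N_T\cap \Phi _U=N_U$. So $P_U$ is a subgroup of $P_T$, and $r_U$
induces a retraction $P_T\to P_U$, denoted by the same symbol. Applying
these retractions, we see that in $P_T$
\begin{equation}\label{cap}
P_U\cap P_{U'}=P_{U\cap U'}\qquad (U,U'\subseteq T).
\end{equation}

Suppose now that $x,y\in T$ are far apart and that $T\sm x$ and
$T\sm y$ belong to $\mathcal T$. We do not require $T\in \mathcal T$.
Put
$$
A=P_{T\sm x},\qquad B=P_{T\sm y},\qquad C=P_{T\sm \{ x,y\} }.
$$
Let $\Omega _T(x,y)$ be the set obtained from the disjoint union of $A$
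and $B$ by identifying the two copies of $C$. No edge joins $x$ to $y$,
so the following rules define a right action of $\Phi _T$ on this set.
\begin{itemize}
\item An edge incident to neither $x$ nor $y$ acts by right
multiplication on both $A$ and $B$.
\item An edge incident to $y$ acts by right multiplication on $A$ and
fixes $B\sm C$ pointwise.
\item An edge incident to $x$ acts by right multiplication on $B$ and
fixes $A\sm C$ pointwise.
\end{itemize}
Thus an element $w\in \Phi _{T\sm x}$ acts as follows:
\begin{equation}\label{act}
a\cdot w=aw\quad (a\in A),\qquad
b\cdot w=b\, r_{T\sm \{ x,y\} }(w)\quad (b\in B\sm C).
\end{equation}
The symmetric formulas hold for $w\in \Phi _{T\sm y}$.

\begin{lem}\label{orbits}
In this situation, let $U\subseteq T$, $U\in \mathcal T$, and
$w\in N_U$. If $x,y\in U$, assume in addition that $w$ acts trivially
on $\Omega _U(x,y)$. Then $w$ acts trivially on $\Omega _T(x,y)$.
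\end{lem}

\begin{proof}
If $x\notin U$, the claim follows from (\ref{act}) and compatibility.
The case $y\notin U$ is symmetric.

Let $x,y\in U$, and put $A'=P_{U\sm x}$, $B'=P_{U\sm y}$,
$C'=P_{U\sm \{ x,y\} }$. By (\ref{cap}), $A'\cap C=B'\cap C=C'$. Hence
for every $c\in C$ the set $cA'\cup cB'$ is $\Phi _U$--invariant and is
isomorphic to $\Omega _U(x,y)$ as a $\Phi _U$--set. So $w$ fixes it
pointwise. Any other point lies in a coset $aA'\subseteq A\sm C$ or in a
coset $bB'\subseteq B\sm C$. On a coset of the first kind, the edges
incident to $x$ act trivially and the other generators of $\Phi _U$ act
by right multiplication. Therefore $w$ acts on it as right
multiplication by $r_{U\sm x}(w)$, which is trivial in $A'$. Cosets of
the second kind are treated in the same way.
\end{proof}

The group $Q$ acts on $E$ by left translations, and hence on $\Phi $.
We denote this action by $w\mapsto {}^gw$.

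\begin{lem}\label{family}
There is a compatible family $(N_T)$, indexed by all subsets of $Q$,
with the following properties.
\begin{enumerate}
\item[(a)] $P_T$ is finite for every clique $T$, and $N_Q$ is the
normal closure in $\Phi $ of the subgroups $N_T$, where $T$ runs over
the cliques.

\item[(b)] $N_Q\le \Phi ^m[\Phi ,\Phi ]$, and
$N_T=\Phi _T^m[\Phi _T,\Phi _T]$ if $T$ has diameter at most $\ell $.

\item[(c)] ${}^gN_T=N_{gT}$ for all $g\in Q$ and $T\subseteq Q$.

\item[(d)] $N_Q$ acts trivially on $\Omega _Q(x,y)$ whenever $x$ and
$y$ are far apart.
\end{enumerate}
\end{lem}

\begin{proof}
We first define $N_T$ for cliques, by induction on $|T|$. Assume that a
compatible family of subgroups of finite index has been defined on all
cliques of smaller cardinality. Let $N_T$ be the set of all
$w\in \Phi _T^m[\Phi _T,\Phi _T]$ such that
\begin{enumerate}
\item[(i)] $r_U(w)\in N_U$ for every proper subset $U$ of $T$;
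\item[(ii)] $w$ acts trivially on $\Omega _T(x,y)$ for all $x,y\in T$
that are far apart.
\end{enumerate}
The sets $\Omega _T(x,y)$ are finite, so $N_T$ is a normal subgroup of
finite index in $\Phi _T$.

The inclusion $r_U(N_T)\le N_U$ holds by (i). To prove that
$N_U\le N_T$, let $w\in N_U$, where $U\subsetneq T$. Then
$w\in \Phi _U^m[\Phi _U,\Phi _U]$. For every $U'\subsetneq T$ we have
$r_{U'}(w)=r_{U\cap U'}(w)\in N_{U\cap U'}\le N_{U'}$, which is (i).
Condition (ii) follows from Lemma \ref{orbits} and from (ii) for $U$.
Thus compatibility is preserved. If $T$ has diameter at most $\ell $,
then (ii) is vacuous, and induction gives
$N_T=\Phi _T^m[\Phi _T,\Phi _T]$.

Now define $N_Q$ as in (a). For every $U\subseteq Q$ and every clique
$T$, we have $r_U(N_T)=r_{U\cap T}(N_T)\le N_{U\cap T}$. It follows that
$r_U(N_Q)\le N_Q$ for all $U$, and that $r_U(N_Q)\le N_U$ if $U$ is a
clique. Consequently, the subgroups $N_Q\cap \Phi _U$, $U\subseteq Q$,
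form a compatible family extending the one already defined. Properties
(a) and (b) are now clear. Property (c) holds because the construction
involves no choices. Finally, $N_U$ acts trivially on $\Omega _Q(x,y)$
for every clique $U$, by (ii) and Lemma \ref{orbits}. This gives (d).
\end{proof}

We fix this family and write $P=P_Q$. Part (a) of the next lemma is a
known consequence of the existence of retractions (cf.\ \cite{ABO}).
All cosets are left cosets.

\begin{lem}\label{cosets}
\begin{enumerate}
\item[(a)] If finitely many cosets $p_iP_{U_i}$ intersect pairwise,
then they have a common element.

\item[(b)] Let $x,y\in Q$ be far apart. Then there are no cosets
$A_1\ne A_2$ of $P_{Q\sm x}$ and $B_1\ne B_2$ of $P_{Q\sm y}$ such that
$A_i\cap B_j\ne \emptyset $ for all $i,j\in \{ 1,2\} $.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By (\ref{cap}), a non--empty intersection of two such cosets is a
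coset of the same kind. By induction it therefore suffices to consider
three cosets. After a translation, they are $P_U$, $P_{U'}$ and
$hP_{U''}$ with $h\in P_U$. Choose $h'\in P_{U'}\cap hP_{U''}$. Since
$r_U$ fixes $h$ and maps each of $P_{U'}$, $P_{U''}$ into itself, the
element $r_U(h')$ lies in all three cosets.

(b) Let $A=P_{Q\sm x}$, $B=P_{Q\sm y}$, $C=P_{Q\sm \{ x,y\} }$, and let
$r$ be the retraction of $P$ onto $C$. Suppose that such cosets exist.
After a translation, $A_1=A$ and $B_1=B$. Then $B_2=aB$ and $A_2=bA$
for some $a\in A\sm C$ and $b\in B\sm C$. Replacing $a$ by
$a\, r(a)^{-1}$ and $b$ by $b\, r(b)^{-1}$, we may assume that
$r(a)=r(b)=1$.

Since $A_2$ meets $B_2$, we have $ab'=ba'$ for some $a'\in A$,
$b'\in B$. Applying $r$, we get $r(a')=r(b')$; call this element $c$.
Applying $r_{Q\sm x}$ and $r_{Q\sm y}$, we get $a'=ac$ and $b'=bc$. Hence
$ab=ba$. On the other hand, $P$ acts on $\Omega _Q(x,y)$ by Lemma
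\ref{family}(d). By (\ref{act}) and its symmetric version, $ab$ takes
the point $1$ to $a\in A\sm C$, while $ba$ takes it to $b\in B\sm C$.
These points are distinct, a contradiction.
\end{proof}

We turn to the cube complex. Let $K$ be the union of those faces of
$[0,1]^Q$ that consist of points whose support is a clique. For
$z\in K$, let $T(z)=\{ x\mid z_x=1\} $. Define
$$
D=(P\times K)/\sim \, ,\qquad \text{where } (p,z)\sim (p',z)
\text{ if } p^{-1}p'\in P_{T(z)}.
$$
For cliques $U\subseteq T$ and $p\in P$, let $[p;U,T]$ be the image in
$D$ of the set of pairs $(p,z)$ such that $z=1$ on $U$ and $z=0$ outside
$T$. This is a cube of dimension $|T\sm U|\le \nu $. It determines, and
is determined by, the triple $(pP_U,U,T)$. The vertices of $D$ are the
cubes $[p;T]=[p;T,T]$.

The edge $[p;T,T\cup x]$, where $x\notin T$, is said to have {\it type}
$x$. It {\it ascends} from $[p;T]$ to $[p;T\cup x]$ and {\it descends} in
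the opposite direction. Opposite sides of a square have the same type,
and adjacent sides have different types. In particular, every
hyperplane has a type.

\begin{lem}\label{cat}
$D$ is a CAT(0) cube complex.
\end{lem}

\begin{proof}
Every edge of the Cayley graph has both ends in a clique. So, by Lemma
\ref{family}(a), $P$ is the direct limit of the groups $P_T$ over all
cliques $T$. Since $K$ is a cone, this implies that $D$ is connected and
simply connected (cf.\ \cite[Chapter II.12]{BH}). Here is the argument.
Connectedness holds because the groups $P_T$ generate $P$. Lift
$\{ 1\} \times K$ to the universal cover of $D$, and write $\tilde z$
for the lift of $(1,z)$. Each $p\in P_T$ fixes the connected set
$\{ (1,z)\mid T\subseteq T(z)\} $ pointwise, so it has a unique lift
$\tilde p$ fixing the corresponding points $\tilde z$. These lifts
define actions of the groups $P_T$ that agree under inclusions, and
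hence an action of $P$. Then $(p,z)\mapsto \tilde p\tilde z$ is a
section of the covering.

By Gromov's criterion \cite[II.5.20]{BH}, it remains to show that the
link of every vertex is a flag simplicial complex. It suffices to
consider $v=[1;T]$. The ascending edges at $v$ correspond to the points
$x\notin T$ for which $T\cup x$ is a clique. The descending edges
correspond to the pairs $(x,pP_{T\sm x})$ with $x\in T$, $p\in P_T$. The
cubes containing $v$ are the cubes $[p;U,T']$ with
$U\subseteq T\subseteq T'$ and $p\in P_T$. By (\ref{cap}), such a cube is
determined by its edges at $v$, so the link is simplicial. A finite set
of edges at $v$ spans a cube if and only if
\begin{itemize}
\item $T$ together with the types of the ascending edges is a clique,
and
\item the cosets of the descending edges have a common element.
\end{itemize}
Both conditions can be checked on pairs of edges, the first by the
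definition of a clique and the second by Lemma \ref{cosets}(a). Thus
the link is flag.
\end{proof}

For $x\in Q$ and a vertex $v=[p;T]$, we put $c_x(v)=pP_{Q\sm x}$ if
$x\notin T$, and $c_x(v)=\ast $ if $x\in T$. The function $c_x$ is
constant along every edge whose type is not $x$.

Conversely, {\it two vertices with the same value $c_x\ne \ast $ are
joined by a path with no edges of type $x$}. Indeed, $[p;T]$ is joined
to $[p;\emptyset ]$ by edges with types in $T$. Moreover, for every
generator $e$ of $P_{Q\sm x}$, both $[p;\emptyset ]$ and
$[pe;\emptyset ]$ are joined in this way to $[p;\{ e_-,e_+\} ]$.

From now on we use the combinatorial metric on $1$--skeleta. We recall
that a path in a CAT(0) cube complex is geodesic if and only if it
crosses no hyperplane twice. Also, a CAT(0) cube complex is hyperbolic
if and only if there is a bound on the numbers $s$ for which the square
grid $[0,s]\times [0,s]$ admits a combinatorial isometric embedding in
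it \cite[Theorem 3.1]{Gen}.

\begin{lem}\label{hyp}
$D$ is hyperbolic.
\end{lem}

\begin{proof}
For a geodesic $\gamma $, let $X(\gamma )$ be the set of all $x\in Q$
such that $c_x$ takes at least two values other than $\ast $ on the
vertices of $\gamma $. We claim that {\it if $X(\gamma )$ is a clique,
then $\gamma $ has length at most $4\nu (\nu +1)$}.

The edges of a given type $x$ along $\gamma $ are alternately ascending
and descending. Suppose that an ascending one precedes a descending
one. Consider the vertex just before the former and the vertex just
after the latter. Both have $c_x\ne \ast $, and they are separated by a
hyperplane of type $x$. So their values of $c_x$ differ, and
$x\in X(\gamma )$. Therefore, if $x\notin X(\gamma )$, then $\gamma $ has
at most one descending edge of type $x$, and has one only if $x$ lies in
the clique of its initial vertex. Similarly, it has at most one
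ascending edge of type $x$, and has one only if $x$ lies in the clique
of its terminal vertex. Hence at most $2\nu $ edges of $\gamma $ have
types outside $X(\gamma )$.

Deleting these edges leaves at most $2\nu +1$ subpaths. Let
$[p_0;T_0],\ldots ,[p_j;T_j]$ be the vertices of one of them. The sets
$T_i$ coincide outside the clique $X(\gamma )$. So any two points of
$T^*=\bigcup _i T_i$ lie either in $X(\gamma )$ or in a common $T_i$, and
$T^*$ is a clique. The coset $p_iP_{T^*}$ does not depend on $i$. Hence
all these vertices are within distance $\nu $ of $[p_0;T^*]$, and the
subpath has length at most $2\nu $. The length of $\gamma $ is thus at
most $2\nu +2\nu (2\nu +1)$, as claimed.

Suppose now that $f\colon [0,s]\times [0,s]\to D$ is a combinatorial
isometric embedding with $s>4\nu (\nu +1)$. Let $\gamma $ be the bottom
side of this grid and $\gamma '$ its left side. By the claim,
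$X(\gamma )$ contains two points at distance greater than $2\ell $, and
$X(\gamma ')$ contains some point $y$. At least one of the first two
points, say $x$, is far apart from $y$.

Since $c_x$ is not constant on $\gamma $, some edge of $\gamma $ has type
$x$. The column of squares above this edge meets every row, so no
vertical edge of the grid has type $x$. Hence $c_x(f(i,j))$ depends only
on $i$. In the same way, $c_y(f(i,j))$ depends only on $j$. Choose
$i_1,i_2$ at which $c_x$ takes distinct values $A_1,A_2\ne \ast $, and
$j_1,j_2$ at which $c_y$ takes distinct values $B_1,B_2\ne \ast $. If
$f(i_\alpha ,j_\beta )=[p;T]$, then $p\in A_\alpha \cap B_\beta $. This
contradicts Lemma \ref{cosets}(b).
\end{proof}

By Lemma \ref{family}(c), we can form the group $P\rtimes Q$. It acts on
$D$ by
$$
(q,g)\cdot [p;U,T]=[q\, {}^gp;\, gU,\, gT].
$$
Let $M$ be the free $\mathbb Z/m\mathbb Z$--module with basis
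$\{ \delta _x\mid x\in Q\} $, on which $Q$ acts by translations. By Lemma
\ref{family}(b), the rule $\partial e=\delta _{e_+}-\delta _{e_-}$
defines a $Q$--equivariant homomorphism $\partial \colon P\to M$. For
every $T$, the elements of $\partial P_T$ are supported in $T$. We put
$$
\phi (p)=\delta _1+\partial p
$$
and call a vertex $[p;T]$ {\it good} if $\phi (p)$ is supported in $T$.
This does not depend on the choice of $p$ in $pP_T$. The coefficients
of $\phi (p)$ add up to $1$, and $m\ge 2$. Hence {\it $T\ne \emptyset $
for every good vertex $[p;T]$}.

Let $D'$ be the union of all cubes with only good vertices, and let $Y$
be the connected component of $D'$ containing the good vertex
$v_0=[1;\{ 1\} ]$. Further, let
$$
\Lambda =\{ (q,g)\in P\rtimes Q\mid \partial q=\delta _g-\delta _1\} .
$$
This is a subgroup, and $\phi (q\, {}^gp)=g\phi (p)$ for all
$(q,g)\in \Lambda $ and $p\in P$. So $\Lambda $ preserves $D'$. We define
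$\Gamma $ to be the stabilizer of $Y$ in $\Lambda $.

\begin{lem}\label{core}
$Y$ is a hyperbolic CAT(0) cube complex, and $\Gamma $ acts on it
properly and cocompactly. In particular, $\Gamma $ is hyperbolic.
\end{lem}

\begin{proof}
The coefficient of $\delta _x$ in $\phi (p)$ depends only on
$pP_{Q\sm x}$. Thus a vertex $v$ is good if and only if, for each $x$,
the value $c_x(v)$ belongs to a certain set that depends only on $x$.
Let $v$ be a vertex of a cube. Every value taken by $c_x$ on the
vertices of this cube is taken at $v$ or at a neighbour of $v$ in the
cube. So if $v$ and these neighbours are good, the whole cube lies in
$D'$. This means that the links in $Y$ are full subcomplexes of the
links in $D$. A connected subcomplex of a CAT(0) cube complex with this
property is convex (see \cite{HW}). By Lemmas \ref{cat} and \ref{hyp},
$Y$ is CAT(0) and hyperbolic.

Let $v=[p;T]$ be a good vertex. Since $T\ne \emptyset $, only finitely
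many cliques contain $T$. As $P_T$ is finite, $v$ has finite valence. If
$(q,g)$ fixes $v$, then $gT=T$. This leaves finitely many choices for
$g$, and for each of them $q$ lies in the finite set
$pP_T({}^gp)^{-1}$. Thus $Y$ is locally finite, and the stabilizers of
its vertices are finite.

The group $Q$ has only finitely many orbits of pairs $(T,\mu )$, where
$T$ is a non--empty clique and $\mu \in M$ is supported in $T$. Suppose
that $[p;T]$ and $[p';T']$ are vertices of $Y$ such that $T'=gT$ and
$\phi (p')=g\phi (p)$ for some $g\in Q$. For $q=p'({}^gp)^{-1}$ we have
$$
\partial q=(\phi (p')-\delta _1)-g(\phi (p)-\delta _1)
=\delta _g-\delta _1.
$$
So $(q,g)$ belongs to $\Lambda $ and takes the first vertex to the
second. Since $Y$ is a component of $D'$, it follows that
$(q,g)\in \Gamma $. Hence $\Gamma $ has finitely many orbits of vertices
in $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
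Define $\rho \colon F\to P\rtimes Q$, in analogy with the Magnus
embedding, by $\rho (a)=(e_a,\bar a)$ for $a\in \mathcal A$, where
$e_a=(1,a)\in E$. Since $\partial e_a=\delta _{\bar a}-\delta _1$, we have
$\rho (a)\in \Lambda $. The good vertices $v_0$ and
$\rho (a)v_0=[e_a;\{ \bar a\} ]$ are both equal or adjacent to the good
vertex $[1;\{ 1,\bar a\} ]$. Hence $\rho (a)v_0\in Y$, and so
$\rho (F)\le \Gamma $. In view of Lemma \ref{core}, it remains to examine
$\ker \rho $.

For $w\in F$, let $\hat w\in \Phi $ be the product of the edges, with
exponents $\pm 1$, along the path that starts at $1$ and has label $w$.
Then $\rho (w)=(\hat wN_Q,\bar w)$. The group $R/R^m[R,R]$ is the first
homology group of the Cayley graph with coefficients in
$\mathbb Z/m\mathbb Z$. It is therefore the subgroup of cycles in the
group of $1$--chains $\Phi /\Phi ^m[\Phi ,\Phi ]$. In other words,
\begin{equation}\label{flow}
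w\in R^m[R,R]\quad \Longleftrightarrow \quad
\bar w=1\ \text{ and }\ \hat w\in \Phi ^m[\Phi ,\Phi ].
\end{equation}
By Lemma \ref{family}(b), this gives $\ker \rho \le R^m[R,R]$.

Conversely, let $w\in R^m[R,R]$ have length at most $\ell $. The set $T$
of vertices of its path has diameter at most $\ell $. By (\ref{flow})
and Lemma \ref{family}(b),
$$
\hat w=r_T(\hat w)\in \Phi _T^m[\Phi _T,\Phi _T]=N_T\le N_Q.
$$
Therefore $\rho (w)=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
(a) Given $\ell $, let $\rho \colon F\to \Gamma $ be as in Theorem
\ref{approx}. By Theorem \ref{Agol}, $\Gamma $ has a finite quotient in
which all non--trivial elements $\rho (w)$ with $|w|\le \ell $ survive.
The kernel of the resulting homomorphism from $F$ to this quotient has
the same elements of length at most $\ell $ as $R^m[R,R]$. Thus
$F/R^m[R,R]$ is LEF.

If $m>\ell $, then $R^m[R,R]$ and $[R,R]$ have the same elements of
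length at most $\ell $. Indeed, the integral $1$--cycle of such an
element has coefficients of absolute value at most $\ell $, so it
vanishes as soon as it vanishes modulo $m$. Hence $F/[R,R]$ is LEF as
well.

(b) Let $F$ have rank $2$, and put $R=F^d$, $m=n/d$. The group
$F/R^m[R,R]$ is LEF by (a), has exponent dividing $n$, and maps onto the
infinite group $B(2,d)$. Its finite approximations have orders tending
to infinity, and any given relation $w^n=1$ holds in all sufficiently
close approximations.
\end{proof}

We end with the case that our method does not reach. The argument
spends a factor $d$ of the exponent on making $Q$ infinite and a factor
$m\ge 2$ on the module $M$, so it requires $n$ to be composite.

\begin{prob}\label{prob}
Does the conclusion of Theorem \ref{main} hold for all sufficiently big
primes $n$?
\end{prob}

A positive answer for a prime $p$ would show that $B(2,p)$ does not have
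property (T). Indeed, by a theorem of Shalom \cite{Sh}, every finitely
generated group with property (T) is a quotient of a finitely presented
one. As in the proof of Corollary \ref{cor1}(b), the latter group would
be large, which is impossible. Whether free Burnside groups of big prime
exponent have property (T) appears to be unknown; see \cite{DS}.


\end{document}
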